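\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{conj}[subsubsection]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bT}{\mathbb T}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bpi}{\boldsymbol\pi}
\newcommand{\e}{\mathsf e}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\LS}{LS}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\Shv}{Shv}
\DeclareMathOperator{\Nilp}{Nilp}
\DeclareMathOperator{\Tr}{Tr}
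\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}

\title[On the canonical filtration for $\GL(n)$]{On the canonical filtration on automorphic functions for $\GL(n)$ via residues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gaitsgory, V.~Lafforgue and Raskin have defined a filtration, indexed by nilpotent orbits, on the finitely supported unramified automorphic functions over a function field. Together with Kazhdan, they conjecture that its closure in $L^2$ is the filtration given by Arthur's $\mathrm{SL}(2)$. We prove this conjecture for $\GL(n)$. We show more precisely that each term of the filtration consists of all finitely supported functions with the prescribed Hecke spectrum, and that it is spanned by degenerate Poincar\'e series. The graded pieces are the coordinate rings of the varieties of Arthur parameters. The proof compares residues of Eisenstein series with a functional attached to a Frobenius-fixed singular covector on the stack of local systems.
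\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The goal of this paper}
The paper \cite{GLR} introduces a \emph{canonical filtration} on the unramified automorphic functions of a split reductive group over a function field. Its definition passes through the geometric Langlands equivalence and involves no analysis. The authors of \cite{GLR}, jointly with D.~Kazhdan, conjecture that it nevertheless recovers Arthur's decomposition of the $L^2$ space. Our goal is to prove this conjecture for $\GL(n)$, for every $n$ and every term of the filtration, and to describe the terms explicitly. We do not prove the conjecture for other groups.

Let $X$ be a smooth projective geometrically connected curve over $\mathbb F_q$, and let $\Bun_n$ be the stack of vector bundles of rank $n$ on $X$. Let $\cA_n$ be the space of finitely supported complex functions on the isomorphism classes in $\Bun_n(\mathbb F_q)$. It is a module over the global spherical Hecke algebra $\bT_n$. We write $L^2$ for its completion with respect to the groupoid measure.

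We label nilpotent orbits in $\mathfrak{gl}_n$ by partitions $\lambda$ of $n$, so that the closure order is the dominance order. The letter $Y$ denotes a closed invariant subset of the nilpotent cone. We regard it as a set of partitions that is closed under going down.

\subsection{The conjecture}

\subsubsection{The canonical filtration}
Put $\e=\overline{\mathbb Q}_\ell$, where $\ell\nmid q$, and fix an isomorphism $\e\simeq\mathbb C$. Let $\LS$ be the stack of local systems of rank $n$ with restricted variation on $\bar X=X\otimes\overline{\mathbb F}_q$, see \cite{AGKRRV1}. Taking the trace of Frobenius in the geometric Langlands equivalence gives an isomorphism
\begin{equation}\label{e:trace}
\Tr(\Fr,\IndCoh_{\Nilp}(\LS))\simeq\cA_n,
\end{equation}
which we recall in \S\ref{ss:inputs}. Let $\IndCoh_Y(\LS)$ be the subcategory of objects with singular support in $Y$. The term $F_Y\subset\cA_n$ of the canonical filtration is the image of $H^0\Tr(\Fr,\IndCoh_Y(\LS))$.

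\subsubsection{Arthur's decomposition}
By \cite{MW89} and \cite{Laf}, there is an orthogonal decomposition $L^2=\bigoplus_\lambda L^2_\lambda$ with the following property. At every place $x$, the Satake parameters in the spectrum of $L^2_\lambda$ have absolute values
\[ q_x^{(a-1)/2},\ q_x^{(a-3)/2},\ \dotsc,\ q_x^{(1-a)/2}, \]
where $a$ runs over the parts of $\lambda$. Put $L^2_Y=\bigoplus_{\lambda\in Y}L^2_\lambda$. For $\GL(n)$, the conjecture of Gaitsgory, Kazhdan, Lafforgue and Raskin reads as follows.

\begin{conj}[{\cite[Introduction]{GLR}}]\label{conj}
The closure of $F_Y$ in $L^2$ is $L^2_Y$.
\end{conj}

Our main result, proved in \S\ref{ss:upper}, also determines $F_Y$ itself.

\begin{thm}\label{thm:main}
For every $Y$ one has $F_Y=\cA_n\cap L^2_Y$, and this subspace is dense in $L^2_Y$. In particular, Conjecture~\ref{conj} holds.
\end{thm}

\subsection{Degenerate Poincar\'e series}
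Let $\fp_n\in\cA_n$ be the vacuum Poincar\'e function: pairing with $\fp_n$ computes the first Whittaker coefficient of an automorphic function. Let $*:\cA_a\otimes\cA_b\to\cA_{a+b}$ be the pseudo-Eisenstein operator. If $\lambda$ has transpose $\mu=(\mu_1,\dotsc,\mu_l)$, let $\cP_\lambda$ be the span of
\[ (\bT_{\mu_1}\fp_{\mu_1})*\dotsb*(\bT_{\mu_l}\fp_{\mu_l})\subset\cA_n. \]
In \S\ref{ss:Z} we define the affine variety $\cZ_\lambda$ of Arthur parameters of type $\lambda$, not necessarily unitary. The following statement is independent of geometric Langlands theory. It is proved in \S\ref{ss:classical}.

\begin{thm}\label{thm:classical}
Put $J_Y=\cA_n\cap L^2_Y$.
\begin{enumerate}
\item[(i)] One has $J_Y=\sum_{\lambda\in Y}\cP_\lambda$.
\item[(ii)] If $\lambda$ is maximal in $Y$, then $J_Y/J_{Y-\{\lambda\}}\simeq\cO(\cZ_\lambda)$ as $\bT_n$-modules.
\item[(iii)] The subspace $J_Y$ is dense in $L^2_Y$.
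\end{enumerate}
\end{thm}

The subspaces $\cP_\lambda$ are spanned by rational-valued functions, so the two theorems have the following consequence.

\begin{cor}
The subspace $F_Y=\sum_{\lambda\in Y}\cP_\lambda$ is defined over $\mathbb Q$. It does not depend on $\ell$ or on the isomorphism $\e\simeq\mathbb C$. The graded piece of the canonical filtration at $\lambda$ is isomorphic to $\cO(\cZ_\lambda)$.
\end{cor}

\subsection{Relation to earlier work}
The term attached to the zero orbit is computed in \cite{GLR} for all groups: it is generated by the vacuum Poincar\'e function over the excursion algebra. We use this result. It is shown in \cite[Corollary 1.1.7]{AR} that the traces defining $F_Y$ lie in degree $0$ and inject into the space of automorphic functions. For semisimple groups, the filtration is proved to be rational in \cite{O1}, and \cite{O2} decomposes the cusp forms according to Arthur type. To our knowledge, the higher terms of the filtration have not previously been matched with the $L^2$ spectrum.

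The description of $\bigoplus_n\cA_n$ as a shuffle algebra, which we recall in \S\ref{ss:transform}, is due to Kapranov, Schiffmann and Vasserot \cite{KSV}. The method of \S\ref{s:Arthur}, which filters symmetric functions by their restrictions to unions of segments, goes back to Feigin and Stoyanovsky \cite{FS}. It is applied to Hall algebras of curves in \cite{NSS}. Proposition~\ref{prop:div} is closely related to the analysis of poles of Eisenstein series in \cite{MW89}. The idea of matching residues of Eisenstein series with fixed loci on the dual side appears in the work of Kazhdan and Okounkov \cite{KO}.

\begin{rem}
Two features of $\GL(n)$ are essential below. The Hecke module $\cA_n$ is isomorphic to an ideal in a quotient of $\bT_n$ (Proposition~\ref{prop:ideal}), and every nilpotent orbit is a Richardson orbit.
\end{rem}

\subsection{Structure of the paper}

\subsubsection{The main body of the paper}
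In Section~\ref{s:Eis} we pair $f\in\cA_n$ with normalized Eisenstein series and obtain a regular function $R_f$ of the cuspidal datum.

In Section~\ref{s:Arthur} we show that the restriction of $R_f$ to $\cZ_\lambda$ detects the component of $f$ in $L^2_\lambda$. We then find its forced zeros and deduce Theorem~\ref{thm:classical}.

In Section~\ref{s:compare} we prove that $F_Y=J_Y$. One inclusion comes from geometric Eisenstein series. For the other, we produce Hecke eigenfunctionals that annihilate $F_Y$, and we identify them with residual Eisenstein series by a multiplicity one argument.

\subsubsection{Appendix~\ref{s:app}}
The appendix constructs these eigenfunctionals.

\subsection{Conventions}
For $f\in\cA_n$ and any function $u$ on $\Bun_n(\mathbb F_q)$, put
\[ \langle f,u\rangle=\sum_{\mathcal E}f(\mathcal E)u(\mathcal E)/|\Aut\mathcal E|. \]
We let $\bT_n$ act on $u$ by convolution and on $\cA_n$ by the transposed operators, so that $\langle Tf,u\rangle=\langle f,Tu\rangle$. The product $*$ is transpose to the normalized constant term $\CT$. Since $\bT_r\fp_r$ is graded by the degree of a bundle, this normalization does not affect $\cP_\lambda$. Neither does translating $\fp_r$ by a line bundle.

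For rational functions on a variety, $\alpha\doteq\beta$ means that $\alpha/\beta$ is a unit, that is, an invertible regular function. All $L$-functions are Euler products over all places.

\section{Eisenstein series and the Hecke algebra}\label{s:Eis}
In this section we identify $\cA_n$ with an ideal in the ring of functions on the variety of cuspidal data.

\subsection{Cuspidal data}

\subsubsection{}
Let $\Sigma_r$ be the set of everywhere unramified irreducible cuspidal automorphic representations of $\GL(r)$, with arbitrary central character. The group $\mathbb C^\times$ acts by $\pi\mapsto\pi\otimes z^{\deg\det}$, with finitely many orbits and finite stabilizers. We regard $\Sigma_r$ as a smooth affine curve whose components are these orbits. On each component choose a unitary base point. If its stabilizer has order $d$, then $w=z^d$ identifies the component with $\mathbb C^\times$. Put $\pi[t]=\pi\otimes|\det|^t$.

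The \emph{rank} of a tuple $\bpi=(\pi_1,\dotsc,\pi_k)$ with $\pi_i\in\Sigma_{r_i}$ is $\sum r_i$. Let $\cS_n$ be the variety of unordered tuples of rank $n$. It is a finite disjoint union of products of symmetric powers of $\mathbb C^\times$. The ring $\cO(\cS_n)$ is generated by the power sums
\[ P_g(\bpi)=\sum_i g(\pi_i),\qquad g\in\cO(\Sigma_1\sqcup\dotsb\sqcup\Sigma_n). \]

\subsubsection{Rankin--Selberg $L$-functions}
Put $\zeta(\pi,\pi')=L(1,\pi\times\pi'^\vee)$. We use the following standard facts; see \cite{JS} and \cite[Chapter VI, Appendix B]{Laf}.
\begin{enumerate}
\item[(L1)] The function $\zeta$ is rational and is invariant under simultaneous twisting. Its only poles are simple poles along $\pi'=\pi$ and $\pi'=\pi[1]$.
\item[(L2)] One has the functional equation $\zeta(\pi,\pi')\doteq\zeta(\pi',\pi[1])$.
\item[(L3)] If $\pi,\pi'$ are unitary, then $L(s,\pi\times\pi'^\vee)$ has no zeros with $\operatorname{Re}s\ge1$.
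\end{enumerate}
It follows that $\zeta$ has no zeros on the divisors $\pi'=\pi[t]$, $t\in\mathbb Z$.

Put $h(\pi,\pi')=1-w(\pi')/w(\pi[1])$ if $\pi$ and $\pi'$ lie in the same component, and $h(\pi,\pi')=1$ otherwise. Thus $h$ is an equation of the divisor $\pi'=\pi[1]$.

\subsection{The image of the Hecke algebra}
The union of the Satake parameters of the entries of $\bpi$ defines a character $T\mapsto T(\bpi)$ of $\bT_n$.

\begin{lem}\label{lem:surj}
The resulting homomorphism $\bT_n\to\cO(\cS_n)$ is surjective.
\end{lem}
\begin{proof}
Let $B$ be its image. Let $p_{x,k}(\pi)$ be the trace of the $k$-th power of the Satake parameter of $\pi$ at $x$. Then $P_g\in B$ for every $g$ in the linear span $\mathcal V$ of the $p_{x,k}$.

Let $\rho_b$ run over the base points of the components of rank at most $n$, and let $d_b$ be the orders of their stabilizers. If $k\deg x=m$, then
\[ p_{x,k}(\rho_b\otimes z^{\deg\det})=z^mp_{x,k}(\rho_b). \]
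In particular, this vanishes unless $d_b\mid m$. Suppose that $d_b$ and $d_c$ divide $m$. Taking the logarithmic derivative of $L(s,\rho_b\times\rho_c^\vee)$ and using (L1) and (L3), we get
\[ \sum_{k\deg x=m}\deg x\cdot p_{x,k}(\rho_b)\overline{p_{x,k}(\rho_c)}=\delta_{bc}d_bq^m+o(q^m). \]
This Gram matrix is invertible for large $m$. Hence, for each component, $\mathcal V$ contains all sufficiently high powers of its coordinate $w$, extended by zero to the other components. Consequently $\mathcal V$ realizes arbitrary jets at any finite set of points.

Let $I\subset\cO(\cS_n)$ be an ideal of finite codimension. The class of $P_g$ modulo $I$ depends only on finitely many jets of $g$. So $B$ surjects onto $\cO(\cS_n)/I$. The ring $\cO(\cS_n)$ is already finite over the Hecke algebra at a single place, because the Satake eigenvalues at that place and their inverses are integral over it. We may therefore take $I=\mathfrak m\cO(\cS_n)$ for each maximal ideal $\mathfrak m\subset B$. Nakayama's lemma finishes the proof.
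\end{proof}

\subsection{The functions $\hat f$ and $R_f$}\label{ss:transform}

\subsubsection{}
A representation $\pi\in\Sigma_r$ is generic and occurs with multiplicity one. So it contains a unique spherical cusp form $u_\pi$ with $\langle\fp_r,u_\pi\rangle=1$. The values of $u_\pi$ are regular functions of $\pi$.

For an ordered tuple $\bpi$ of rank $n$, let $E(\bpi)$ be the Eisenstein series induced from $\bigotimes u_{\pi_i}$. Its values are rational functions of $\bpi$, and it is a Hecke eigenform with eigenvalues $T(\bpi)$. By the functional equations, permuting the entries of $\bpi$ multiplies it by a scalar \cite[IV.1]{MW}. The formulas of Shahidi \cite{Sh} and Casselman--Shalika \cite{CS} give
\begin{equation}\label{e:Whit}
\langle\fp_n,E(\bpi)\rangle\doteq\prod_{i<j}\zeta(\pi_i,\pi_j)^{-1}.
\end{equation}
For $f\in\cA_n$, define
\[ \hat f(\bpi)=\frac{\langle f,E(\bpi)\rangle}{\langle\fp_n,E(\bpi)\rangle},\qquad
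R_f(\bpi)=\hat f(\bpi)\prod_{i\ne j}h(\pi_i,\pi_j). \]
Both are symmetric, so they are rational functions on $\cS_n$. For $f=T\fp_n$ we have $\hat f(\bpi)=T(\bpi)$.

The next lemma is the shuffle formula of \cite{KSV} in our normalization.

\begin{lem}\label{lem:shuffle}
Let $f=f_1*\dotsb*f_l$ with $f_t\in\cA_{n_t}$. Then
\begin{equation}\label{e:shuffle}
\hat f(\pi_1,\dotsc,\pi_k)=\sum_\kappa\epsilon_\kappa(\bpi)\prod_{t=1}^l\hat f_t(\bpi_{\kappa^{-1}(t)})\prod_{\kappa(i)<\kappa(j)}\zeta(\pi_i,\pi_j).
\end{equation}
Here $\kappa$ runs over the maps $\{1,\dotsc,k\}\to\{1,\dotsc,l\}$ such that each subtuple $\bpi_{\kappa^{-1}(t)}$ has rank $n_t$. The functions $\epsilon_\kappa$ are units that do not depend on the $f_t$.
\end{lem}
\begin{proof}
We have $\langle f,E(\bpi)\rangle=\langle\bigotimes f_t,\CT E(\bpi)\rangle$. By \cite[II.1.7]{MW} and the Gindikin--Karpelevich formula,
\[ \CT E(\bpi)=\sum_\kappa c_\kappa\bigotimes_tE(\bpi_{\kappa^{-1}(t)}),\qquad
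c_\kappa\doteq\prod_{\substack{i<j\\ \kappa(i)>\kappa(j)}}\frac{L(0,\pi_i\times\pi_j^\vee)}{L(1,\pi_i\times\pi_j^\vee)}. \]
By (L2), $L(0,\pi_i\times\pi_j^\vee)\doteq\zeta(\pi_j,\pi_i)$. Now apply \eqref{e:Whit} to $\bpi$ and to each $\bpi_{\kappa^{-1}(t)}$.
\end{proof}

\subsubsection{}\label{sss:span}
The space $\cA_n$ is spanned by the products $c_1*\dotsb*c_l$ of finitely supported cuspidal functions. Indeed, in each degree the annihilator of the span of the proper products is the space of cuspidal functions. That space is finite dimensional and consists of finitely supported functions \cite[I.2.9]{MW}. The pairing is non-degenerate on it, so it is a complement to the span of the proper products. Now use induction on $n$.

If $c\in\cA_r$ is cuspidal, then $\hat c$ is regular on $\Sigma_r$ and vanishes on tuples with more than one entry. So for $f=c_1*\dotsb*c_l$ only bijections $\kappa$ contribute to \eqref{e:shuffle}.

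\begin{prop}\label{prop:ideal}
The map $f\mapsto R_f$ is an isomorphism of $\bT_n$-modules from $\cA_n$ onto an ideal of $\cO(\cS_n)$.
\end{prop}
\begin{proof}
By \S\ref{sss:span}, \eqref{e:shuffle} and (L1), the function $R_f$ on ordered tuples has at most simple poles, and they lie on the diagonals $\pi_i=\pi_j$. A symmetric function has even order along a diagonal, so $R_f$ is regular. The map is $\bT_n$-linear, and its image is an ideal by Lemma~\ref{lem:surj}.

Suppose that $R_f=0$. Then $f$ pairs trivially with every $E(\bpi)$. Products of cuspidal functions are contour integrals of such Eisenstein series. So $f$ pairs trivially with $\cA_n$ by \S\ref{sss:span}, and $f=0$.
\end{proof}

\begin{cor}\label{cor:mult}
Let $\bpi\in\cS_n$, and suppose that $R_f(\bpi)\ne0$ for some $f\in\cA_n$. Then every functional $\varphi$ on $\cA_n$ satisfying $\varphi\circ T=T(\bpi)\varphi$ for all $T\in\bT_n$ is a multiple of $f\mapsto R_f(\bpi)$.
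\end{cor}
\begin{proof}
Let $I$ be the ideal of Proposition~\ref{prop:ideal}, and let $\mathfrak m$ be the maximal ideal of $\bpi$. The functionals in question form the dual of $I/\mathfrak mI$. Since $I\not\subset\mathfrak m$, this space is one dimensional.
\end{proof}

\section{Restriction to Arthur parameters}\label{s:Arthur}
We now restrict $R_f$ to the loci on which $\bpi$ is a union of segments. Because of the factors $h$, these restrictions are iterated residues of $\hat f$.

\subsection{The varieties $\cZ_\lambda$}\label{ss:Z}
A \emph{segment} is a pair $(\rho,a)$ with $\rho\in\Sigma_r$ and $a\ge1$. Its \emph{entries} are $\rho,\rho[1],\dotsc,\rho[a-1]$, in this order. The \emph{type} of a finite multiset of segments is the partition to which each $(\rho,a)$ contributes $r$ parts equal to $a$. If $\lambda$ has $m_a$ parts equal to $a$, the multisets of type $\lambda$ form the variety
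\[ \cZ_\lambda=\prod_a\cS_{m_a}. \]
Listing all the entries defines a morphism $\cZ_\lambda\to\cS_n$. Let $R_{f,\lambda}\in\cO(\cZ_\lambda)$ be the pullback of $R_f$.

Numbering the segments gives a finite cover of each component of $\cZ_\lambda$ by a torus, which we call the \emph{ordered cover}. Let $\cZ^u_\lambda\subset\cZ_\lambda$ be the compact subset on which $\rho[(a-1)/2]$ is unitary for every segment. It is Zariski dense. Its preimage in each ordered cover is a coset of the maximal compact subgroup, so it carries a Haar measure class.

\subsection{The spectral decomposition}
We recall the theorem of M\oe glin and Waldspurger \cite{MW89} in the unramified case. Let $\rho\in\Sigma_r$ be unitary. Then
\[ E(\pi_1,\dotsc,\pi_a)\prod_{i<a}h(\pi_{i+1},\pi_i) \]
is regular at $(\rho[\frac{a-1}2],\dotsc,\rho[\frac{1-a}2])$, and its value $u_{\rho,a}$ at this point is nonzero. Up to scalars, the $u_{\rho,a}$ are exactly the spherical Hecke eigenforms that are square integrable modulo the center.

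The summand $L^2_\lambda$ is the part of Langlands' decomposition \cite[Chapter VI]{MW} formed by the Eisenstein series induced from the products $\bigotimes u_{\rho_i,a_i}$ of type $\lambda$.

\begin{prop}\label{prop:Planch}
Let $\mathrm{pr}_\lambda$ be the orthogonal projection onto $L^2_\lambda$. There is a measure $m_\lambda$ in the Haar measure class on $\cZ^u_\lambda$ such that
\[ \|\mathrm{pr}_\lambda f\|^2=\int_{\cZ^u_\lambda}|R_{f,\lambda}|^2\,dm_\lambda,\qquad f\in\cA_n. \]
Consequently,
\begin{equation}\label{e:J}
J_Y=\{f\in\cA_n\mid R_{f,\nu}=0\text{ for all }\nu\notin Y\}.
\end{equation}
\end{prop}
\begin{proof}
Fix an ordered cover. Arrange $\bpi$ segment by segment, reversing the order of the entries within each segment. Multiply $E(\bpi)$ by the factors $h(\pi_{i+1},\pi_i)$ for consecutive entries of a segment, and restrict to the ordered cover. By induction in stages, the result is the Eisenstein series $E'$ induced from twists of the forms $u_{\rho_i,a_i}$. This holds first in the domain of convergence of $E'$, and then everywhere by continuation.

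The remaining factors $h$ in the definition of $R_f$ are generically nonzero on the ordered cover. The factors $\zeta$ in \eqref{e:Whit} are generically finite and nonzero there: within a segment they are values $L(t,\rho\times\rho^\vee)$ at integers $t\ge2$. Thus $R_{f,\lambda}=C\cdot\langle f,E'\rangle$, where $C$ is a nonzero rational function independent of $f$. The formula is now Langlands' Plancherel formula. Equality \eqref{e:J} follows because $\cZ_\lambda^u$ is Zariski dense.
\end{proof}

\subsection{Restriction of Poincar\'e series}
Let $\mu=(\mu_1,\dotsc,\mu_l)$ be the transpose of $\lambda$. For $z\in\cZ_\lambda$, let $z^{(t)}\in\cS_{\mu_t}$ be the tuple formed by the $t$-th entries of those segments of $z$ that have length at least $t$. Put
\[ D_\lambda=R_{\fp_{\mu_1}*\dotsb*\fp_{\mu_l},\,\lambda}\in\cO(\cZ_\lambda). \]

\begin{prop}\label{prop:P}
\begin{enumerate}
\item[(i)] If $f\in\cP_\lambda$, then $R_{f,\nu}=0$ unless $\nu\le\lambda$.
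\item[(ii)] The map $f\mapsto R_{f,\lambda}$ sends $\cP_\lambda$ onto $D_\lambda\cO(\cZ_\lambda)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $f=f_1*\dotsb*f_l$ with $f_t\in\bT_{\mu_t}\fp_{\mu_t}$. The functions $\hat f_t$ are regular. At a general point of a component of $\cZ_\nu$ the entries are distinct, and $\pi_j=\pi_i[1]$ holds only for consecutive entries of a segment. So each term of \eqref{e:shuffle}, multiplied by $\prod_{i\ne j}h(\pi_i,\pi_j)$, is regular at such a point. It vanishes there unless every vanishing factor $h$ is cancelled by a pole of $\zeta$. This happens only if $\kappa$ is strictly increasing along every segment.

Such a $\kappa$ defines a matrix of zeros and ones with $l$ columns. A segment $(\rho,a)$ with $\rho\in\Sigma_r$ gives $r$ equal rows, with ones in the columns to which $\kappa$ sends its entries. The row sums are the parts of $\nu$, and the column sums are the $\mu_t$. Hence
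\[ \nu_1+\dotsb+\nu_s\le\sum_t\min(\mu_t,s)=\lambda_1+\dotsb+\lambda_s \]
for all $s$, which proves (i).

If $\nu=\lambda$, the first column must have a one in every row. Continuing column by column, we see that $\kappa$ sends the $t$-th entry of each segment to $t$. So a single term survives, and
\[ R_{f,\lambda}(z)=D_\lambda(z)\prod_t\hat f_t(z^{(t)}). \]
By Lemma~\ref{lem:surj}, the $\hat f_t$ are arbitrary elements of $\cO(\cS_{\mu_t})$. For any $g$, the function $\sum_{(\rho,a)\in z,\ a\ge t}g(\rho)$ is a power sum in $z^{(t)}$. Taking differences, we obtain the power sums on each factor $\cS_{m_t}$ of $\cZ_\lambda$. These generate $\cO(\cZ_\lambda)$, which proves (ii).
\end{proof}

\subsubsection{A formula for $D_\lambda$}
We work on an ordered cover. Let $A=(\rho,a)$ and $B=(\rho',b)$ be two of the segments, with $a\ge b$. Write $A_i=\rho[i]$ and $B_j=\rho'[j]$, where $0\le i<a$ and $0\le j<b$. For $e\in\mathbb Z$ put
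\[ \xi_e=\zeta(\rho,\rho'[e]),\qquad N_e=\#\{(i,j)\mid j-i=e\},\qquad M_e=\min(N_e,N_{e-1}). \]
The sequence $N_e$ rises in steps of one from $N_{-a}=0$ to $N_{b-a}=b$. It is then constant up to $e=0$, and falls in steps of one to $N_b=0$. By (L2),
\begin{equation}\label{e:xi}
\zeta(A_i,B_j)=\xi_{j-i},\qquad \zeta(B_j,A_i)\doteq\xi_{j-i+1}.
\end{equation}

In the surviving term for $D_\lambda$, the pair $(i,j)$ contributes $\zeta(A_i,B_j)$ if $i<j$, contributes $\zeta(B_j,A_i)$ if $i>j$, and contributes no factor $\zeta$ if $i=j$. So $\xi_e$ occurs $N_e$ times for $e\ge1$ and $N_{e-1}$ times for $e\le0$. In both cases this number is $M_e$. The factors that involve a single segment restrict to a unit, by (L1)--(L3). Therefore
\begin{equation}\label{e:D}
D_\lambda\doteq\prod_{\{A,B\}}\Big(\prod_{i,j}h(A_i,B_j)h(B_j,A_i)\prod_e\xi_e^{M_e}\Big).
\end{equation}
In particular, $D_\lambda$ is nonzero on every component of $\cZ_\lambda$.

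\subsection{Divisibility}

\begin{prop}\label{prop:div}
Let $f\in\cA_n$, and suppose that $R_{f,\nu}=0$ for all $\nu>\lambda$. Then $R_{f,\lambda}\in D_\lambda\cO(\cZ_\lambda)$.
\end{prop}
\begin{proof}
It suffices to show that $\ord_{\mathfrak d}R_{f,\lambda}\ge\ord_{\mathfrak d}D_\lambda$ for each prime divisor $\mathfrak d$ of an ordered cover along which $D_\lambda$ vanishes. By \eqref{e:D}, such a divisor is obtained by fixing the relative twist of one pair of segments $A,B$, while the other segments remain free. We keep the notation above and distinguish two cases.

\emph{Case 1: $\mathfrak d$ is given by $\rho'=\rho[t]$ with $t\in\mathbb Z$.} Put $e=-t$. The factors $h$ in \eqref{e:D} vanish to total order $N_{e+1}+N_{e-1}$. The functions $\xi_e$ and $\xi_{e+1}$ have simple poles along $\mathfrak d$, and the other $\xi$'s have order zero. Thus
\[ \ord_{\mathfrak d}D_\lambda=\max(N_{e+1}-N_e,0)+\max(N_{e-1}-N_e,0). \]
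This equals $1$ if $a-b<t\le a$ or $-b\le t<0$, and equals $0$ otherwise.

When it equals $1$, the union of the integer intervals $[0,a-1]$ and $[t,t+b-1]$ is an interval of length greater than $a$. On $\mathfrak d$ we may then replace $A,B$ by the segments $A\cup B$ and $A\cap B$, omitting the latter if it is empty. This does not change the multiset of entries, and the new type $\nu$ satisfies $\nu>\lambda$. Since $R_{f,\nu}=0$, the function $R_{f,\lambda}$ vanishes on $\mathfrak d$.

\emph{Case 2: $\mathfrak d$ is not of this form.} At the generic point of $\mathfrak d$ the factors $h(A_i,B_j)$ and $h(B_j,A_i)$ are invertible, and the $\xi_e$ are regular. So
\[ \ord_{\mathfrak d}D_\lambda=\sum_eM_e\ord_{\mathfrak d}\xi_e. \]
We prove the required inequality for every $f\in\cA_n$. By \S\ref{sss:span} we may assume that $f$ is a product of cuspidal functions. Then the terms of \eqref{e:shuffle} are indexed by total orders $\prec$ on the entries.

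At a general point of $\mathfrak d$ the entries are distinct. As in the proof of Proposition~\ref{prop:P}, each term of $R_f$ is regular there, and it restricts to zero on the ordered cover unless $\prec$ is increasing along every segment. It remains to check that, for such an order, $\xi_e$ occurs at least $M_e$ times.

By \eqref{e:xi}, a pair $(i,j)$ with $j-i=e$ contributes $\xi_e$ if $A_i\prec B_j$. A pair with $j-i=e-1$ contributes $\xi_e$ if $B_j\prec A_i$.

If $e\ge1$, match each of the $N_e$ pairs $(i,j)$ with $j-i=e$ to the pair $(i,j-1)$. Either $A_i\prec B_j$ or $B_{j-1}\prec B_j\prec A_i$, so one of the two pairs contributes $\xi_e$.

If $e\le0$, match each of the $N_{e-1}$ pairs $(i,j)$ with $j-i=e-1$ to the pair $(i-1,j)$. Either $B_j\prec A_i$ or $A_{i-1}\prec A_i\prec B_j$, so again one of the two contributes $\xi_e$.

In both cases we have found $M_e$ occurrences.
\end{proof}

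\subsection{Proof of Theorem~\ref{thm:classical}}\label{ss:classical}
We use \eqref{e:J} and argue by induction on the cardinality of $Y$. The case $Y=\emptyset$ is trivial. Let $\lambda$ be maximal in $Y$, and put $Y'=Y-\{\lambda\}$.

The map $J_Y\to\cO(\cZ_\lambda)$, $f\mapsto R_{f,\lambda}$, is $\bT_n$-linear and has kernel $J_{Y'}$. Its image lies in $D_\lambda\cO(\cZ_\lambda)$ by Proposition~\ref{prop:div}. By Proposition~\ref{prop:P}, the subspace $\cP_\lambda$ lies in $J_Y$ and maps onto $D_\lambda\cO(\cZ_\lambda)$. Hence $J_Y=J_{Y'}+\cP_\lambda$. Since $D_\lambda$ is not a zero divisor, this proves (i) and (ii).

By induction, the closure of $J_Y$ contains $L^2_{Y'}$. So for (iii) it suffices to show that $\mathrm{pr}_\lambda\cP_\lambda$ is dense in $L^2_\lambda$. Proposition~\ref{prop:Planch} embeds $L^2_\lambda$ isometrically in $L^2(\cZ^u_\lambda,m_\lambda)$, and $\mathrm{pr}_\lambda\cP_\lambda$ goes to $D_\lambda\cO(\cZ_\lambda)$. The restrictions of regular functions to $\cZ^u_\lambda$ separate points and are closed under complex conjugation. By the Stone--Weierstrass theorem, they are dense in the $L^2$ space of the finite measure $|D_\lambda|^2m_\lambda$. Since $D_\lambda\ne0$ almost everywhere, $D_\lambda\cO(\cZ_\lambda)$ is dense in $L^2(\cZ_\lambda^u,m_\lambda)$. \qed

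\section{Comparison with the canonical filtration}\label{s:compare}
We state the results from geometric Langlands theory that we need, and then prove that $F_Y=J_Y$.

\subsection{Recollections}\label{ss:inputs}
The following statements hold for $\GL(n)$ and for its Levi subgroups, under the standing conventions of \cite{GLR,GR}.

\begin{enumerate}
\item[(G1)] There is an equivalence
\[ \mathbb L:\Shv_{\Nilp}(\Bun_n)\simeq\IndCoh_{\Nilp}(\LS) \]
compatible with Frobenius and with Hecke functors \cite{GR}. For a general group, \cite{GR} obtains a union of components of $\LS$; for $\GL(n)$ all components occur. The local term map identifies the trace of Frobenius on the left side with $\cA_n$ \cite{AGKRRV3}. This gives \eqref{e:trace}.

\item[(G2)] The map $\Tr(\Fr,\IndCoh_{\Nilp}(\LS))\to\Tr(\Fr,\IndCoh(\LS))$ is an isomorphism. See \cite[Introduction]{GLR} for this statement and its source.

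\item[(G3)] The term of the canonical filtration attached to the zero orbit is generated by the vacuum Poincar\'e function over the excursion algebra \cite{GLR}. In particular, it contains all Hecke translates of that function.

\item[(G4)] The equivalence $\mathbb L$ intertwines the geometric Eisenstein functor $\Eis_!$ with the spectral Eisenstein functor, up to a cohomological shift and a translation by a bundle for the center of the Levi subgroup \cite{GR}. Both functors preserve compact objects.

\item[(G5)] The local term maps for Frobenius commute with $*$-pullback and $!$-pushforward \cite{GV}. Hence $\Eis_!$ and the Hecke functors induce on traces the pseudo-Eisenstein and Hecke operators.
\end{enumerate}

\subsection{The inclusion $J_Y\subset F_Y$}

\begin{prop}\label{prop:lower}
If $\lambda\in Y$, then $\cP_\lambda\subset F_Y$. Consequently $J_Y\subset F_Y$.
\end{prop}
\begin{proof}
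Let $\mu$ be the transpose of $\lambda$, and let $M=\prod\GL(\mu_t)$. The spectral Eisenstein functor is pull-push along
\[ \LS_{\check M}\xleftarrow{\ \mathsf q\ }\LS_{\check P}\xrightarrow{\ \mathsf p\ }\LS, \]
where $\mathsf q$ is quasi-smooth and $\mathsf p$ is proper. We apply the functoriality of singular support \cite[\S7]{AG}. Pullback along $\mathsf q$ preserves the condition of having zero singular support. The pushforward of such an object along $\mathsf p$ has singular support in the set of covectors that annihilate the Lie algebra of some reduction to $\check P$. These covectors lie in conjugates of its nilradical.

The union of the conjugates of the nilradical is the closure of the orbit of type $\lambda$, which is contained in $Y$. By (G4), the functor $\Eis_!$ therefore sends the subcategory attached to the zero orbit for $M$ into $\mathbb L^{-1}\IndCoh_Y(\LS)$. Passing to traces and using (G3) and (G5), we get $\cP_\lambda\subset F_Y$. The last assertion follows from Theorem~\ref{thm:classical}(i).
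\end{proof}

\subsection{The inclusion $F_Y\subset J_Y$}\label{ss:upper}
Let $\sigma$ be a Weil local system of rank $n$ on $X$. Its Frobenius eigenvalues define a character $T\mapsto T(\sigma)$ of $\bT_n$. The following proposition is proved in Appendix~\ref{s:app}.

\begin{prop}\label{prop:phi}
Assume that:
\begin{enumerate}
\item[(a)] the restriction of $\sigma$ to $\bar X$ is semisimple;
\item[(b)] $N:\sigma\to\sigma(1)$ is a morphism of Weil local systems, and $\gamma$ is an action of $\Gm$ on the Weil local system $\sigma$ under which $N$ has weight $1$;
\item[(c)] $1$ is not an eigenvalue of Frobenius on $H^1(\bar X,\End\sigma)$.
\end{enumerate}
Then there is a nonzero functional $\varphi$ on $\cA_n$ such that $\varphi\circ T=T(\sigma)\varphi$ for all $T\in\bT_n$, and $\varphi(F_Y)=0$ whenever $Y$ does not contain the Jordan type of $N$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
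Let $\lambda\notin Y$ and $z\in\cZ_\lambda$. Let $\bpi\in\cS_n$ be the image of $z$. By L.~Lafforgue's theorem \cite{Laf}, there is a Weil local system $\sigma$ with $T(\sigma)=T(\bpi)$. It is a direct sum of irreducible Weil local systems, one for each entry of $\bpi$, so (a) holds.

The summands belonging to one segment are consecutive Tate twists of a single local system $\tau$. Let $N$ map each summand isomorphically onto the twist of the neighboring one and annihilate the last. Let $\gamma$ act on these summands by consecutive characters. Then (b) holds, and $N$ has Jordan type $\lambda$.

We claim that (c) holds on a dense open subset of $\cZ_\lambda$. A pair of summands from one segment contributes $H^1(\bar X,\End\tau)(m)$ for an integer $m$. By \cite{Laf} and \cite{De}, this space is pure of odd weight, so $1$ is not an eigenvalue. For a pair of summands from different segments, twisting one of the segments rescales all the eigenvalues. So $1$ is not an eigenvalue for general $z$.

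Take $z$ such that (c) holds and $D_\lambda(z)\ne0$. By the definition of $D_\lambda$, Corollary~\ref{cor:mult} applies to $\bpi$. Hence the functional of Proposition~\ref{prop:phi} is a nonzero multiple of $f\mapsto R_{f,\lambda}(z)$. It follows that $R_{f,\lambda}(z)=0$ for all $f\in F_Y$.

Such points $z$ are dense in $\cZ_\lambda$, so $R_{f,\lambda}=0$. By \eqref{e:J} we get $F_Y\subset J_Y$. Proposition~\ref{prop:lower} gives the opposite inclusion, and density is Theorem~\ref{thm:classical}(iii).
\end{proof}

\appendix

\section{The functional attached to a fixed covector}\label{s:app}
We prove Proposition~\ref{prop:phi}. The functional is induced by a functor to vector spaces, which takes the fiber of an ind-coherent sheaf at the singular covector $N$. The construction rests on the Koszul duality of \cite[\S5]{AG}. For singular support on the formal stack $\LS$, see \cite[\S21]{AGKRRV1}.

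\subsection{A derived point of $\LS$}

\subsubsection{}\label{sss:supp}
Put $H^i=H^i(\bar X,\End\sigma)$ and $V=H^2$. The tangent complex of $\LS$ at $\sigma$ is
\[ \mathsf T=R\Gamma(\bar X,\End\sigma)[1], \]
so $H^1(\mathsf T)=V$. The space of singular covectors at $\sigma$ is $V^\vee=H^0(1)$. Thus $N$ is a Frobenius-fixed element of $V^\vee$.

Put $S=\Sym(V[-2])$, and let $i:\Spec\e\to\LS$ be the point $\sigma$. For $\cF\in\IndCoh(\LS)$, the algebra $S$ acts on $H^\bullet(i^!\cF)$. If $\cF\in\IndCoh_Y(\LS)$, this module is supported on the covectors whose Jordan type lies in $Y$ \cite[\S6]{AG}.

\subsubsection{}
Let $Z=\Spec\Sym(V^\vee[1])$. This is a quasi-smooth derived scheme whose classical truncation is a point. The group $\Gm$ acts on $V$ through $\gamma$, and the action commutes with Frobenius. So Frobenius acts on $Z/\Gm$. The pair $(\sigma,\gamma)$ defines a Frobenius-equivariant map $B\Gm\to\LS$.

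\begin{lem}\label{lem:j}
This map extends to a Frobenius-equivariant map $j:Z/\Gm\to\LS$ that induces the identity on $H^1$ of the tangent complexes. The functor $j^!$ preserves coherent objects.
\end{lem}
\begin{proof}
We extend along the Postnikov tower of $Z$, using $\pi_k\cO_Z=\wedge^kV^\vee$. At step $k\ge1$, the obstruction lies in $(H^{k+1}(\mathsf T)\otimes\wedge^kV^\vee)^{\Gm}$, which is zero. The homotopy classes of extensions form a torsor under $(H^k(\mathsf T)\otimes\wedge^kV^\vee)^{\Gm}$. This group is $\End(V)^{\Gm}$ for $k=1$ and is zero for $k\ge2$.

So extensions are classified by the endomorphism of $V$ that they induce. Let $j$ correspond to the identity. The maps $\Fr\circ j$ and $j\circ\Fr$ induce the same endomorphism, and hence are isomorphic.

The relative tangent complex of $j$ has cohomology $H^0/\operatorname{Lie}\Gm$ in degree $0$, has cohomology $H^1$ in degree $1$, and has none in higher degrees. Thus $j$ is quasi-smooth. In particular it has finite Tor dimension, which gives the last assertion.
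\end{proof}

\subsection{The functor $\Phi$}
Koszul duality, given by the $!$-fiber at the closed point, identifies $\IndCoh(Z/\Gm)$ with the category of $\Gm$-equivariant DG modules over $S$. Coherent objects correspond to perfect modules, and the skyscraper sheaf corresponds to $S$. Applied to $j^!\cF$, it makes $i^!\cF$ an equivariant DG module over $S$. On cohomology this is the action of \S\ref{sss:supp}.

Let $u$ be a Frobenius-invariant variable of degree $2$ and $\Gm$-weight $-1$. The homomorphism
\[ S\to\e[u^{\pm1}],\qquad v\mapsto\langle N,v\rangle u, \]
commutes with $\Gm$ and with Frobenius. Define
\[ \Phi(\cF)=\big(i^!\cF\otimes_S\e[u^{\pm1}]\big)^{\Gm}. \]
Each weight space of $\e[u^{\pm1}]$ is one dimensional. So by Lemma~\ref{lem:j}, $\Phi$ is a continuous functor from $\IndCoh(\LS)$ to complexes of vector spaces that preserves compact objects and commutes with Frobenius. It therefore induces a functional on $\Tr(\Fr,\IndCoh(\LS))$. By (G2) and \eqref{e:trace}, this is a functional $\varphi$ on $\cA_n$.

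Let $W=\bigoplus W_k$ be a finite-dimensional representation of $\Gm$ with a commuting action of Frobenius. Multiplication by $u^k$ shows that tensoring $j^!\cF$ with $W$ has the effect
\begin{equation}\label{e:shear}
\Phi(\cF)\ \longmapsto\ \Phi(\cF)\otimes\bigoplus_kW_k[-2k],
\end{equation}
compatibly with Frobenius. The shifts are even, so they do not affect traces.

\subsection{Proof of Proposition~\ref{prop:phi}}

\subsubsection{Vanishing on $F_Y$}
Suppose that $Y$ does not contain the Jordan type of $N$. Choose a homogeneous polynomial $g\in S$ on $V^\vee$ that vanishes on the covectors of type in $Y$ and satisfies $g(N)\ne0$. If $\cF\in\IndCoh_Y(\LS)$, then $(i^!\cF)[g^{-1}]=0$ by \S\ref{sss:supp}. The image of $g$ in $\e[u^{\pm1}]$ is invertible, so $\Phi(\cF)=0$. Thus $\Phi$ vanishes on $\IndCoh_Y(\LS)$, and $\varphi(F_Y)=0$.

\subsubsection{The Hecke property}
Let $T$ be the Hecke operator attached to a place $x$ and a representation $U$ of the dual group. By (G1) and (G5), it is induced on the trace by tensoring with the vector bundle
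\[ \mathcal U=\bigotimes_{\bar x\mid x}\mathcal U_{\bar x}. \]
Here $\mathcal U_{\bar x}$ is the evaluation bundle of $U$ at the geometric point $\bar x$, and Frobenius permutes the factors cyclically. The trace of Frobenius on the fiber $W$ of $\mathcal U$ at $\sigma$ is $T(\sigma)$.

Vector bundles on $Z/\Gm$, and homotopy classes of maps between them, are determined by their restrictions to $B\Gm$. Hence $j^*\mathcal U\simeq W\otimes\cO$, compatibly with Frobenius. Now \eqref{e:shear} gives $\varphi\circ T=T(\sigma)\varphi$. Such operators generate $\bT_n$.

\subsubsection{Non-vanishing}
By (a), the point $\sigma$ of $\LS$ is closed. Let
\[ \mathsf r:B\Aut(\sigma|_{\bar X})\to\LS \]
be its residual gerbe, and put $\cF=\mathsf r_*\omega$. This is a compact Frobenius-equivariant object. It therefore has a class in $\Tr(\Fr,\IndCoh(\LS))$, and the value of $\varphi$ on this class is the trace of Frobenius on $\Phi(\cF)$.

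The fiber product of $j$ and $\mathsf r$ has the form $Z'/\Gm$, where $Z'$ is a derived closed subscheme of $Z$ whose classical truncation is a point. The computation of the relative tangent complex in Lemma~\ref{lem:j} shows that $Z'$ has tangent complex $H^1[-1]$. So $Z'$ is quasi-smooth, and $\pi_k\cO_{Z'}=\wedge^k(H^1)^\vee$.

By base change, $j^!\cF$ is the direct image of the dualizing sheaf of $Z'/\Gm$. Up to a common shift and a twist by a line, its cohomology sheaf in degree $k$ is the skyscraper with fiber $\wedge^kH^1$. The truncation filtration is preserved by Frobenius. Using \eqref{e:shear}, we find that the trace of Frobenius on $\Phi(\cF)$ is a nonzero multiple of
\[ \sum_k(-1)^k\operatorname{tr}(\Fr,\wedge^kH^1)=\det(1-\Fr,H^1). \]
This is nonzero by (c). Hence $\varphi\ne0$. \qed

\end{document}
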